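\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_{q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
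\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\cod}{cod}

\begin{document}
\title[Reductive groups over finite local rings]{Representations of reductive groups over finite local rings, and a counterexample to Onn's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cO$ be a complete discrete valuation ring with maximal ideal $\mfp$ and residue field $\F_q$ of characteristic $p$. For every reductive group scheme $\G$ and every $p$, we show that the character degrees of $\G(\cO/\mfp^r)$, counted with multiplicity, depend only on the ring $\cO/\mfp^{r-1}$, for $r\geq2$. In particular, they agree for $\G(\F_q[t]/t^2)$ and $\G(W_2(\F_q))$. Conversely, when $r\geq3$ and $p$ is large in terms of $r$, the groups $\SL_n(\cO/\mfp^r)$ and $\SL_n(\F_q[t]/t^r)$ have the same character degrees for all $n$ only if $p\in\mfp^{r-1}$. The same holds for $\GL_n$, which disproves a conjecture of Onn.
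\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\cO$ and $\cO'$ are complete discrete valuation rings with the same finite residue field $\F_q$, of characteristic $p$. We denote the maximal ideal of $\cO$ by $\mfp$ and put $\cO_r=\cO/\mfp^r$, and likewise for $\cO'$. The set of irreducible complex characters of degree $d$ of a finite group $\Gamma$ is written $\Irr_d(\Gamma)$. This paper is about the equality
\begin{equation}\label{eq:equality}
\#\Irr_d(\G(\cO_r))=\#\Irr_d(\G(\cO'_r))\qquad\text{for all }d\geq1,
\end{equation}
where $\G$ is a reductive group scheme (with connected fibres).

For $r=2$ the only rings are $\F_q[t]/t^2$ and the Witt ring $W_2(\F_q)$. In this case Singla \cite{Singla-GL,Singla-classical} established \eqref{eq:equality} for $\GL_n$ and, with restrictions on $p$, for other classical groups. Stasinski and Vera-Gajardo \cite{SV} treated every $\G$ for which $p$ is very good, and Stasinski \cite{Stasinski} then settled $\SL_n$ with $p\mid n$.

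Onn \cite{Onn} conjectured that \eqref{eq:equality} holds for $\GL_n$ for all $n$, $r$ and $q$, and proved it for $n=2$. It is known for $\GL_3$ and $\SL_3$ when $p>3$ \cite{OPS}. Hadas \cite{Hadas} proved it for $\F_q[t]/t^r$ and $W_r(\F_q)$ when $p$ is large in terms of $\G$ and $r$. It can fail for $\SL_2$ and $\SL_4$ with $p=2$ and for $\SL_3$ with $p=3$ \cite{HS,Ronen}. To our knowledge, no failure was known for $\GL_n$, or at a very good prime; see \cite[Remark~4.1]{Singla-2026} for a recent account.

We prove two results. The first (Theorem~\ref{thm:A}) says that for every $\G$, every $p$ and every $r\geq2$,
\[
\cO_{r-1}\cong\cO'_{r-1}\quad\Longrightarrow\quad\eqref{eq:equality}.
\]
For $r=2$ the hypothesis is automatic, so this extends the theorem of \cite{Stasinski} from $\SL_n$ to all reductive groups, bad primes included.

The second (Theorem~\ref{thm:B}) shows that the first is sharp. Let $r\geq3$, let $p$ exceed an explicit bound depending only on $r$, and suppose that $\cO_{r-1}\not\cong\F_q[t]/t^{r-1}$. Then, for infinitely many $n$ prime to $p$, there is a $d$ such that
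\[
\Irr_d(\G(\F_q[t]/t^r))\neq\emptyset\qquad\text{and}\qquad\Irr_d(\G(\cO_r))=\emptyset,
\]
for both $\G=\SL_n$ and $\G=\GL_n$. This applies, for instance, to $\cO_r=\Z/p^3$ for every prime $p>591$. In particular, Onn's conjecture is false.

The main ingredient of the first result is that every character of the congruence kernel of $\G(W_2(\F_q))$ extends to its stabiliser (Section~\ref{sec:extension}). In \cite{SV} this was shown when the component group of the corresponding centraliser has order prime to $p$. We avoid component groups by using Kempf's optimal parabolic subgroups to pass to closed coadjoint orbits.

For the second result, we show in Sections~\ref{sec:degrees} and~\ref{sec:transfer} that a single character degree of a large general linear group can record the lengths of all the modules of intertwiners between finitely many given matrices. In Section~\ref{sec:B} we construct matrices over $\F_q[t]/t^r$ for which these lengths cannot be reproduced over $\cO_r$.

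\section{Notational preliminaries}

We fix a prime element $\varpi$ of $\cO$ and write $R=\cO_r$. This ring is self-injective, and it is naturally an algebra over the Witt vectors $W(\F_q)$. The length of an $R$-module is denoted by $\len$. Subalgebras of $\M_n(R)$ are $R$-subalgebras containing $1$.

For square matrices $X,Y$ over $R$, possibly of different sizes, put
\[
\pair XY=\len\{Z\mid XZ=ZY\}.
\]
The maps $Z\mapsto XZ-ZY$ and $Z\mapsto ZX-YZ$ are adjoint under the trace pairing, so $\pair XY=\pair YX$. We call $X$ \emph{absolutely indecomposable} if its centraliser algebra is local with residue field $\F_q$. Note that a subalgebra of a finite local algebra with residue field $\F_q$ is again local with residue field $\F_q$.

For a partition $\mu$, let $|\mu|$ be its size, let $H(\mu)$ be the multiset of its hook lengths, and put $\kappa(\mu)=\sum_i(i-1)\mu_i$. The rectangular partition with $u$ rows of length $m$ is written $(m^u)$. For $\chi\in\Irr(\Gamma)$ we put $\cod\chi=|\Gamma|/\chi(1)$.

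Suppose that a subgroup $K$ of some group normalises a subgroup $N$ and fixes a linear character of $N$. If a linear character of $K$ agrees with it on $K\cap N$, then the two have a common extension to $KN$. We refer to this as \emph{gluing}.

\section{Extension of characters to the stabiliser}\label{sec:extension}

Let $\G$ be a reductive group scheme over $W(\F_q)$. Put $\Lambda=W_2(\Fb)$, $G=\G(\Fb)$ and $\mfg=\Lie(G)$. The reduction map $\rho:\G(\Lambda)\to G$ is surjective. By means of the isomorphism of $\Lambda$-modules $p\Lambda\cong\Fb$, $p\mapsto1$, we identify its kernel with $\mfg$, on which $G$ acts by the adjoint action. Fix a character $\psi$ of the additive group $\Fb$ which is non-trivial on $\F_q$. For $\beta\in\mfg^*$ put $\psi_\beta=\psi\circ\beta$, and let $C_G(\beta)$ be the (reduced) stabiliser of $\beta$.

\begin{prop}\label{prop:extension}
For every $\beta\in\mfg^*$, the character $\psi_\beta$ extends to a linear character of $\rho^{-1}(C_G(\beta))$.
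\end{prop}

Over $\Lambda$ the group $\G$ is split. Let $\mathbb T$ be a split maximal torus, $\mathbb N$ its normaliser and $T=\mathbb T(\Fb)$. Over a finite field, the next lemma is known from the theory of the principal series \cite{HK}.

\begin{lem}\label{lem:normaliser}
Every character $\chi$ of $\mathbb T(\Lambda)$ extends to its stabiliser in $\mathbb N(\Lambda)$.
\end{lem}

\begin{proof}
Let $n_w$ be the Tits representatives of the elements of the Weyl group; they are defined over $\Z$. By \cite[Lemma~2.1.A]{LS},
\[
n_vn_w=\Big(\prod_{\alpha\in\Phi(v,w)}\alpha^\vee(-1)\Big)n_{vw},
\]
where $\Phi(v,w)$ is the set of roots $\alpha>0$ with $v^{-1}\alpha<0$ and $(vw)^{-1}\alpha>0$. Let $\Phi'$ be the set of roots with $\chi(\alpha^\vee(-1))=-1$, and let $l(w)$ be the number of positive $\alpha\in\Phi'$ with $w^{-1}\alpha<0$. If $v$ and $w$ fix $\chi$, then they preserve $\Phi'=-\Phi'$. Sorting the $\alpha\in\Phi'$ by the signs of $\alpha$, $v^{-1}\alpha$ and $(vw)^{-1}\alpha$ gives
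\[
l(v)+l(w)-l(vw)=2\,\#(\Phi'\cap\Phi(v,w)).
\]
Hence $sn_w\mapsto\chi(s)(\sqrt{-1})^{l(w)}$, for $s\in\mathbb T(\Lambda)$, is an extension.
\end{proof}

\begin{lem}\label{lem:closed}
Proposition~\ref{prop:extension} holds when the orbit of $\beta$ is closed.
\end{lem}

\begin{proof}
By \cite[Lemma~3.1]{SV}, which holds for every $p$, some conjugate of $\beta$ vanishes on the Lie algebra of the unipotent radical of a Borel subgroup containing $T$. Its limit under a regular dominant cocharacter is fixed by $T$ and lies in the orbit. We may therefore assume that $H=C_G(\beta)$ contains $T$. The orbit is affine, hence so is $G/H$, and thus $H^\circ$ is reductive \cite{Richardson}.

Let $H_1=[H^\circ,H^\circ]$. Let $N$ be the subgroup of $H$ normalising both $T$ and a fixed Borel subgroup of $H^\circ$ containing $T$. Then $H=H_1N$ and $H_1\cap N\subseteq T$. The group $\Gamma=\rho^{-1}(H)/\ker\psi_\beta$ is a central extension of $H$ by a group of order dividing $p$. Let $\Gamma_N$ be the preimage of $N$ in $\Gamma$.

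By \cite[\S\S6--7]{Steinberg}, the group of $\Fb$-points of a simply connected semisimple group is perfect, and all its central extensions split. So the simply connected covering of $H_1$ lifts to a homomorphism into $\Gamma$, with image $\Gamma_1$, say. The kernel of the covering has order prime to $p$, so $\Gamma_1$ maps isomorphically onto $H_1$. Moreover, $\Gamma_1$ is the commutator subgroup of the preimage of $H_1$. It is therefore normal, and $\Gamma=\Gamma_N\Gamma_1$.

The multiplicative section gives $\mathbb T(\Lambda)=T\times\Lie(T)$. Let $\chi$ be trivial on the first factor and equal to $\psi_\beta$ on the second. It is fixed by $N$, so by Lemma~\ref{lem:normaliser} it extends to the preimage of $N$ in $\mathbb N(\Lambda)$. This preimage meets $\mfg$ in $\Lie(T)$, so gluing with $\psi_\beta$ gives a character $\tilde\chi$ of $\Gamma_N$. On the preimage of $T$ we have $\tilde\chi^p=1$. The elements of $\Gamma_1\cap\Gamma_N\cong H_1\cap T$ lie in this preimage and have order prime to $p$, so $\tilde\chi$ is trivial on them. Now glue $\tilde\chi$ with the trivial character of $\Gamma_1$.
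\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:extension}]
Suppose that the orbit of $\beta$ is not closed. By Kempf's theorem \cite[Theorem~3.4 and Corollary~3.5]{Kempf}, there is a cocharacter $\lambda$ such that $\beta_0=\lim_{s\to0}\lambda(s)\beta$ exists and has a closed orbit, and such that $C_G(\beta)$ lies in the parabolic subgroup $P$ defined by $\lambda$. After conjugating $\beta$, we may assume that $\lambda$ is a cocharacter of $T$, and hence of $\mathbb T$. It then defines a smooth subgroup scheme $\mathbb P$ over $\Lambda$ lifting $P$, and a homomorphism
\[
c:\mathbb P\longrightarrow\G,\qquad c(g)=\lim_{s\to0}\lambda(s)g\lambda(s)^{-1}
\]
(see \cite[Theorem~4.1.7]{Conrad}). Passing to the limit shows that $c(C_G(\beta))\subseteq C_G(\beta_0)$, and that $\beta=\beta_0\circ dc$ on $\Lie(P)$.

Let $\chi_0$ be an extension of $\psi_{\beta_0}$ given by Lemma~\ref{lem:closed}. Then $\chi_0\circ c$ is a character of $K=\mathbb P(\Lambda)\cap\rho^{-1}(C_G(\beta))$ which agrees with $\psi_\beta$ on $K\cap\mfg=\Lie(P)$. Since $\mathbb P$ is smooth, $K\mfg=\rho^{-1}(C_G(\beta))$, and we conclude by gluing.
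\end{proof}

\section{The first main result}

\begin{thm}\label{thm:A}
Let $\G$ be a reductive group scheme over $W(\F_q)$ and let $r\geq2$. If $\cO_{r-1}\cong\cO'_{r-1}$ as $W(\F_q)$-algebras, then
\[
\#\Irr_d(\G(\cO_r))=\#\Irr_d(\G(\cO'_r))\qquad\text{for all }d\geq1.
\]
In particular, $\C[\G(\F_q[t]/t^2)]\cong\C[\G(W_2(\F_q))]$, with no condition on $p$.
\end{thm}

\begin{proof}
Identify $\cO_{r-1}$ with $\cO'_{r-1}$, and choose a prime element $\varpi'$ of $\cO'$ having the same image there as $\varpi$. Put
\[
A=\cO_r\times_{\cO_{r-1}}\cO'_r,\qquad Q=A/(\varpi,\varpi')A.
\]
The kernel of $A\to\cO_{r-1}$ is an $\F_q$-vector space with basis $(\varpi^{r-1},0)$, $(0,\varpi'^{\,r-1})$. It meets $(\varpi,\varpi')A$ in the line spanned by the sum of these two vectors. So $Q$ is a local ring of length two, and the two basis vectors map to opposite generators of its maximal ideal.

Let $\mfg_0=\Lie(\G)(\F_q)$. Using these bases, the kernel of $\G(A)\to\G(\cO_{r-1})$ is $\mfg_0\oplus\mfg_0$, the kernel of $\G(Q)\to\G(\F_q)$ is $\mfg_0$, and $\G(A)\to\G(Q)$ restricts to $(Y,Y')\mapsto Y-Y'$. The characters of $\mfg_0$ are the $\psi_\beta$ with $\beta\in\mfg_0^*$. Each of them extends to its stabiliser in $\G(Q)$. Indeed, if $p=0$ in $Q$, then $\G(Q)=\mfg_0\rtimes\G(\F_q)$. Otherwise $Q=W_2(\F_q)$, and we restrict the character given by Proposition~\ref{prop:extension}.

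Let $\Gamma$ be the stabiliser of $\beta$ in $\G(A)$. Pulling back such an extension gives a linear character of $\Gamma$ which restricts to $\psi_\beta\times\psi_\beta^{-1}$ on $\mfg_0\oplus\mfg_0$. Multiplication by it is a degree-preserving bijection
\[
\Irr(\Gamma\mid1\times\psi_\beta)\longrightarrow\Irr(\Gamma\mid\psi_\beta\times1).
\]
The two sides are the sets of irreducible characters above $\psi_\beta$ of the stabilisers of $\psi_\beta$ in $\G(\cO'_r)$ and $\G(\cO_r)$, respectively. The index of either stabiliser is the size of the $\G(\F_q)$-orbit of $\beta$. The theorem follows from the Clifford correspondence \cite[(6.11)]{Isaacs}, by summing over the orbits.
\end{proof}

\section{Character degrees of $\GL_n(R)$}\label{sec:degrees}

From now on $p\geq5$, and $\psi$ denotes a character of the additive group $R$ which is non-trivial on $\varpi^{r-1}R$. Put $E=\M_n(R)$. In this section we express the character degrees of $E^\times$ in terms of subalgebras of $E$. The reduction is modelled on the proof of the Gutkin--Halasi theorem for algebra groups \cite{Halasi,Boyarchenko}, and the use of logarithms on the orbit method, as in \cite{Kazhdan}. The point is that $n$ may be much larger than $p$.

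\subsection{Chains}

Let $I$ be a nilpotent ideal of a subalgebra $A\subseteq E$. Call a function $\tau:I\to\C^\times$ \emph{multiplicative} if $1+z\mapsto\tau(z)$ is a character of $1+I$; we denote this character by $\tau$ too. Call it \emph{additive} if it is the restriction of $\tau_X(z)=\psi(\Tr(Xz))$ for some $X\in E$. In either case, for $A$-subbimodules $U,V$ of $E$ with $UV+VU\subseteq I$, put
\[
U_\tau(V)=\{a\in U\mid\tau(ab)=\tau(ba)\text{ for all }b\in V\}.
\]
This is an additive group. In the multiplicative case this follows from the identities
\[
1+(a+a')b=(1+a'b')(1+ab),\qquad1+b(a+a')=(1+ba)(1+b'a'),
\]
where $b'=b(1+ab)^{-1}=(1+ba)^{-1}b\in V$. It follows that $A_\tau(I)$ is a subalgebra. In the multiplicative case, its unit group is the stabiliser of $\tau$ in $A^\times$.

\begin{defn}
A multiplicative (respectively additive) \emph{chain} is a sequence
\[
E=A_0\supseteq\dots\supseteq A_s=A\supseteq I=I_s\supseteq\dots\supseteq I_0=0,
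\]
together with a multiplicative (respectively additive) function $\tau$ on $I$, such that $I_j$ is a nilpotent ideal of $A_{j-1}$ and $A_j=(A_{j-1})_\tau(I_j)$ for $1\leq j\leq s$. We write $J$ for the Jacobson radical of $A$ and put $S=A/J$. The chain is \emph{terminal} if $J^2\subseteq I$ and $J_\tau(J)=I$.
\end{defn}

In any chain, $\tau(ab)=\tau(ba)$ for $a\in A$ and $b\in I$. Consider a multiplicative chain, and let $x,y$ lie in an ideal $I'$ of $A$ with $I'^2\subseteq I$. Put $g=1+x$, $h=1+yg$ and $y'=y(1+y)^{-1}$. Then $ghg^{-1}=(1+xy')(1+y)$ and $h=(1+y)(1+y'x)$, so
\begin{equation}\label{eq:commutator}
\tau(ghg^{-1}h^{-1}-1)=\tau(xy')/\tau(y'x).
\end{equation}
As $y$ runs through $I'$, so do $y'$ and $h-1$.

\begin{lem}\label{lem:prolong}
Every additive chain with $\tau=\tau_X$ can be prolonged to a terminal one with the same $X$. Every irreducible character of $E^\times$ is induced from an element of $\Irr(A^\times\mid\tau)$, for some terminal multiplicative chain.
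\end{lem}

\begin{proof}
Given a chain which is not terminal, we first find an ideal $I'$ of $A$ with
\[
I\subsetneq I'\subseteq J,\qquad I'^2\subseteq I,\qquad I'_\tau(I')=I'.
\]
If $J^2\subseteq I$, take $I'=J_\tau(J)$. This is an ideal, because for $a\in I'$, $b\in J$ and $c\in A$ we have $\tau(cab)=\tau(abc)=\tau(bca)$ and $\tau(acb)=\tau(cba)=\tau(bac)$. Otherwise, let $j\geq2$ be minimal with $J^{j+1}\subseteq I$ and take $I'=I+J^j$. For $u,v\in J$ and $b\in I'$ we have $vb,bu\in I$, so $\tau(uvb)=\tau(vbu)=\tau(buv)$. Hence the group $J_\tau(I')$ contains $J^2+I\supseteq I'$.

An additive chain is now prolonged by $I'$ and $A_{\tau_X}(I')$. For a multiplicative chain, let $\pi\in\Irr(A^\times\mid\tau)$. By \eqref{eq:commutator} the group $(1+I')/\ker\tau$ is abelian, so $\pi$ lies above a linear character $\tau'$ of $1+I'$ extending $\tau$. We prolong the chain by $I'$ and $A'=A_{\tau'}(I')$. By the Clifford correspondence, $\pi$ is induced from an element of $\Irr(A'^\times\mid\tau')$. Both processes terminate, because $I$ grows. For the second assertion, start with $s=0$.
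\end{proof}

The algebra $S$ is a product of algebras $\M_a(\F_{q^f})$. By Green's degree formula \cite[IV, (6.7)]{Macdonald}, each $\sigma\in\Irr(S^\times)$ gives a finite family of pairs $(f_c,\mu_c)$, with $f_c$ a positive integer and $\mu_c$ a non-empty partition, such that
\[
\cod\sigma=|S|^{1/2}\prod_c\Big(q^{-f_c(|\mu_c|/2+\kappa(\mu_c))}\prod_{h\in H(\mu_c)}(q^{f_ch}-1)\Big).
\]
Each index $c$ is attached to a simple factor of $S$. The indices attached to a factor $\M_a(\F_{q^f})$ satisfy $f\mid f_c$ and $\sum f_c|\mu_c|=af$. For every partition $\mu$ of $a$, some unipotent character of $\GL_a(\F_q)$ gives the single pair $(1,\mu)$.

Let $\nu_c$ be the multiplicity in the $A$-module $\F_q^n$ of the simple module of the factor to which $c$ is attached. It is positive, because idempotents lift from $S$ to $A$. If the factor is split, then $\nu_c$ is the rank of the corresponding primitive idempotents of $A$. Counting dimensions, we get
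\begin{equation}\label{eq:size}
n=\sum_c\nu_cf_c|\mu_c|.
\end{equation}

\begin{lem}\label{lem:degree}
For every terminal multiplicative chain and every $\sigma\in\Irr(S^\times)$, there is a $\chi\in\Irr(E^\times)$ with
\begin{equation}\label{eq:degree}
\cod\chi=(|A||I|)^{1/2}\prod_c\Big(q^{-f_c(|\mu_c|/2+\kappa(\mu_c))}\prod_{h\in H(\mu_c)}(q^{f_ch}-1)\Big).
\end{equation}
Every $\chi\in\Irr(E^\times)$ satisfies \eqref{eq:degree} for some such chain and $\sigma$.
\end{lem}

\begin{proof}
By \eqref{eq:commutator}, $\tau$ defines a non-degenerate commutator pairing on the abelian group $(1+J)/(1+I)$. So there is a unique $\eta\in\Irr(1+J\mid\tau)$. It has degree $|J/I|^{1/2}$ and is fixed by $A^\times$.

The obstruction to extending $\eta$ to $A^\times$ lies in $H^2(S^\times,\C^\times)$. Its order is a power of $p$, since it vanishes on all subgroups of order prime to $p$ \cite[(8.16)]{Isaacs}. Now $S^\times$ has a subgroup of index prime to $p$ which is a product of groups $\SL_a(\F_{q^f})$. As $p\geq5$, these are perfect and have trivial Schur multiplier \cite[\S\S6--7]{Steinberg}. Hence $\eta$ has an extension $\tilde\eta$, and $\Irr(A^\times\mid\tau)=\{\tilde\eta\sigma\mid\sigma\in\Irr(S^\times)\}$ by \cite[(6.17)]{Isaacs}.

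Applying the Clifford correspondence along the chain, we see that $\tilde\eta\sigma$ induces an irreducible character $\chi$ of $E^\times$. We have $\cod\chi=\cod(\tilde\eta\sigma)=(|J||I|)^{1/2}\cod\sigma$, which is \eqref{eq:degree}. The last assertion follows from Lemma~\ref{lem:prolong}.
\end{proof}

\subsection{Linearisation}

Let $1=\sum_ae_a$ be a decomposition into orthogonal idempotents of $E$, and let $n_a$ be the rank of $e_a$.

\begin{lem}\label{lem:linearise}
Assume that $rn_a<p$ for all $a$. A sequence $(A_j,I_j)$ with all $e_a\in A$ is a terminal chain for some multiplicative $\tau$ if and only if it is a terminal chain for $\tau_X$, for some $X$ commuting with all $e_a$.
\end{lem}

\begin{proof}
The $n_a$-th power of the nilpotent ring $e_aIe_a$ vanishes modulo $\varpi$, so $(e_aIe_a)^{p-1}=0$. Hence $\exp$ and $\log$ are defined on this ring. Given either of $\tau$ and $X$, we first construct the other so that
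\begin{equation}\label{eq:match}
\tau(z)=\tau_X(\log(1+e_aze_a))\qquad\text{for all }a\text{ and all }z\in e_aI\cup Ie_a.
\end{equation}

Let $\tau$ be given. By the Lazard correspondence \cite{Lazard}, $z\mapsto\tau(\exp(z)-1)$ is a character of the additive group $e_aIe_a$. It is therefore the restriction of $\tau_{X_a}$ for some $X_a\in e_aEe_a$. Put $X=\sum_aX_a$. Then \eqref{eq:match} holds, because $\tau(e_az)=\tau(ze_a)$ for $z\in I$.

Let $X$ be given. Since $I$ is an $R$-module, $\Tr(Xzz')=\Tr(Xz'z)$ for $z,z'\in I$. Consider the quiver with vertices $a$ and two arrows $\xi_{ab},\xi'_{ab}$ for each ordered pair $(a,b)$. Put $\xi=\sum\xi_{ab}$ and $\xi'=\sum\xi'_{ab}$. The completed path algebra over $\mathbb Q$, modulo the closed span of the commutators, has a topological basis consisting of the closed paths up to rotation. In this quotient the Baker--Campbell--Hausdorff formula gives
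\[
\log(1+\xi+\xi'+\xi\xi')=\log(1+\xi)+\log(1+\xi').
\]
A closed path occurring in $\log(1+\xi)$ has coefficient $\pm1/s$, where $s$ is the order of its group of rotational symmetries. Call a closed path \emph{heavy} if it passes through some vertex at least $p$ times; this is the case whenever $s\geq p$. Deleting the heavy paths from $\log(1+\xi)$ thus leaves a series $L(\xi)$ with coefficients in $\Z_{(p)}$. The substitution $\xi\mapsto\xi+\xi'+\xi\xi'$ takes heavy paths to sums of heavy paths. Hence
\[
L(\xi+\xi'+\xi\xi')-L(\xi)-L(\xi')
\]
is a $\Z_{(p)}$-linear combination of heavy paths.

For $z,z'\in I$, evaluate a closed path by substituting $e_aze_b$ and $e_az'e_b$ for $\xi_{ab}$ and $\xi'_{ab}$, and applying $\Tr(X\,\cdot\,)$. The value is invariant under rotation. It is zero for long paths, as $I$ is nilpotent, and for heavy paths, as $(e_aIe_a)^p=0$. So $\tau(z)=\psi(L(z))$ is multiplicative. It satisfies \eqref{eq:match}, because only the powers of $\xi_{aa}$ contribute there.

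It remains to show that \eqref{eq:match} implies $U_\tau(V)=U_{\tau_X}(V)$ for all $U,V$. Both functions take equal values at $e_az$ and $ze_a$, so both groups are stable under multiplication by the $e_a$ on either side. It is therefore enough to consider $y\in e_aUe_b$. By \eqref{eq:match}, in both conditions on $y$ we need only test elements $v\in e_bVe_a$. For these,
\[
\frac{\tau(yv)}{\tau(vy)}=\tau_X\Big(\sum_{i=1}^{p-1}\frac{(-1)^{i-1}}{i}\,[y,(vy)^{i-1}v]\Big).
\]
If $y\in U_{\tau_X}(V)$, this equals $1$. Conversely, suppose that it equals $1$ for all $v$. Replace $v$ by $jv$ for $j=1,\dots,p-1$. The matrix $(j^i)_{1\leq i,j<p}$ is invertible over $\Z_{(p)}$, so $\tau_X([y,v])=1$.
\end{proof}

\begin{lem}\label{lem:lengths}
Take a terminal chain for $\tau_X$, where $X$ commutes with all $e_a$. Assume that each $e_aAe_a$ is local with residue field $\F_q$, so that each $e_a$ belongs to one simple factor of $S$. Let $X_a$ be the restriction of $X$ to $e_aR^n$. Then $X_a$ is absolutely indecomposable, and
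\[
|A||I|=q^{\,rn^2+\sum_{a,b}\gamma_{ab}},\qquad\gamma_{ab}=\pair{X_a}{X_b}-\epsilon_{ab},
\]
where $\epsilon_{ab}\in\{0,1\}$, $\epsilon_{aa}=1$, and $\epsilon_{ab}=0$ if $e_a$ and $e_b$ belong to different factors. The numbers $n_a$ and $\gamma_{ab}$ depend only on the factors to which $e_a$ and $e_b$ belong. In particular, $\gamma_{ab}=\gamma_{ba}$.
\end{lem}

\begin{proof}
Define $\gamma_{ab}=\len(e_aAe_b)+\len(e_bIe_a)-rn_an_b$. This gives the formula for $|A||I|$. Primitive idempotents belonging to the same factor are conjugate under $A^\times$, so $n_a$ and $\gamma_{ab}$ depend only on the factors.

The radical of the form $(y,v)\mapsto\Tr(X[y,v])$ on $E$ is the centraliser $Z$ of $X$. By induction on $j$, the orthogonal complement of $I_j$ in $E$ is $A_j$. In particular $Z\subseteq A$, so $X_a$ is absolutely indecomposable. Since the chain is terminal, $Z\cap J=Z\cap I$. The restriction of the form to $e_aEe_b\times e_bIe_a$ thus has left kernel $e_aAe_b$ and right kernel $e_b(Z\cap J)e_a$. The quotients by the two kernels have equal length, so $\gamma_{ab}=\len e_b(Z\cap J)e_a$. This equals $\pair{X_a}{X_b}-\epsilon_{ab}$, where $\epsilon_{ab}$ is the dimension of the image of $e_bZe_a$ in $e_bSe_a$.
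\end{proof}

\section{From character degrees to matrices}\label{sec:transfer}

We will repeat each of the given matrices with a large generic multiplicity, and then recover the numbers $\gamma_{ab}$ from their sum. The idea is suggested by Lov\'asz's recovery of a finite structure from homomorphism counts \cite{Lovasz}. First we show that the multiplicities can be read off from the part of \eqref{eq:degree} which is prime to $p$.

\begin{lem}\label{lem:hooks}
Let $b_1<\dots<b_k<2b_1$, $C$ and $u>17C^2$ be positive integers. Let $M$ be a sufficiently large integer, and put $m_i=Mb_i$. Suppose that positive integers $f_c,\nu_c$ and non-empty partitions $\mu_c$ satisfy
\[
\sum_c\nu_cf_c|\mu_c|=CuM,\qquad\bigsqcup_cf_cH(\mu_c)=\bigsqcup_{i=1}^kH(m_i^u).
\]
Then all $f_c$ equal $1$, and the $\mu_c$ are the $k$ rectangles $(m_i^u)$, up to order and transposition.
\end{lem}

\begin{proof}
Implied constants are independent of $M$ and of the family. Let $N(h)$ be the multiplicity of $h$ in the multiset above, so that
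\[
N(h)=\sum_i\max\{0,\min\{h,u,m_i+u-h\}\}.
\]
Let $N_1(h)$ be the contribution of the $c$ with $f_c=1$. By a \emph{diagram} we mean the diagram of such a $\mu_c$, and by a \emph{line} a row or column of a diagram.

\emph{Step 1: the shape of the diagrams.} A box with hook length at least $M/2$ lies on a line of length at least $M/4$. There are $O(1)$ such lines, and so $O(1)$ boxes lying on two of them. The hook lengths along a line of length $\lambda$ are distinct, and beyond its first $\sqrt M$ boxes the lines crossing it have length $O(\sqrt M)$. These hook lengths therefore form a set which differs from $\{1,\dots,\lambda\}$ in $O(\sqrt M)$ elements. So for all but $O(\sqrt M)$ integers $h\geq M/2$, the number of lines of length at least $h$ is $N_1(h)$.

For a prime $h\geq M/2$ we have $N_1(h)=N(h)$ unless $h$ is one of the $f_c$, which excludes $O(1)$ primes. By the prime number theorem, each of the intervals $(m_i-M/10,m_i)$ and $(m_i+u,m_i+M/10)$ contains a prime avoiding both kinds of exception. Call these primes $h_i$ and $h'_i$. Exactly $N(h_i)-N(h'_i)=u$ lines have length in $[h_i,h'_i)$.

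A line of length $\lambda\geq M/2$ determines a corner of its diagram, namely the last box of the last parallel line of the same length. One coordinate of this corner is $\lambda$ and the other is $O(1)$. Different $i$ thus give different corners. But the diagrams have only $N(1)=k$ corners in all. Hence the $u$ lines belonging to $i$ are parallel, lie in one diagram and have a common length $m'_i$, and there are no further corners.

If a diagram contained both a row and a column among these lines, it would have a hook length at least $2(m_1-M/10)-1>m_k+u$, which is impossible. After transposing, the diagrams are therefore obtained by stacking the $k$ rectangles $((m'_i)^u)$, each used once, where $|m'_i-m_i|<M/10$.

\emph{Step 2: each diagram is one rectangle.} The $m'_i$ and their differences exceed $M/2$. So for $h<M/2$ we have $N_1(h)=k\min\{h,u\}=N(h)$. Hence every $f_c>1$ is at least $M/2$, and
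\begin{equation}\label{eq:budget}
\sum_{f_c>1}\nu_c|\mu_c|\leq2Cu.
\end{equation}
Put $\delta_i=m_i-m'_i$. Comparing the cardinalities of the two multisets gives $\sum_i\delta_i\leq2C$.

Let $w_i$ be the number of rows below the $i$-th rectangle in its diagram. If the first box of a row has hook length $h$, then the row also contains the hook lengths $h-1,\dots,h-m'_1+1$. Since $2m_1\geq m_k+M$, it follows that $m'_i+w_i$ occurs in every row of the $j$-th rectangle, for all $j\geq i$. Thus $N(m'_i+w_i)\geq u(k-i+1)$, which forces $m'_i+w_i\leq m_i$. So $0\leq w_i\leq\delta_i$ for all $i$, and then $\delta_i\leq2C<u$. As $u$ divides $w_i$, we get $w_i=0$.

\emph{Step 3: all $\delta_i$ vanish.} The elements of the multiset which remain for the $c$ with $f_c>1$ are
\[
m_i+y-j\qquad(1\leq i\leq k,\quad0\leq y<u,\quad0\leq j<\delta_i).
\]
The ratio of any two of them is less than $2$, so each of these $\mu_c$ is a single box. We may thus index these $c$ by the triples $(i,y,j)$, and the others by $i$. Reducing the first hypothesis modulo $M$ shows that $M$ divides
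\[
\Delta=\sum_{i,y,j}\nu_{iyj}(y-j)-u\sum_i\nu_i\delta_i.
\]
We have $\nu_i\leq2C$, and $\sum\nu_{iyj}\leq2Cu$ by \eqref{eq:budget}. So $\Delta=O(1)$, and hence $\Delta=0$. If some $\delta_i$ were positive, we would have $\Delta\geq u(u-1)/2-4C^2u-4C^2u>0$.
\end{proof}

\begin{prop}\label{prop:transfer}
Let $r\geq3$, $R=\cO_r$ and $R'=\cO'_r$. Let $X_1,\dots,X_k$ be square matrices over $R$ of sizes $n_i<p/r$, with $n_1=1$. Assume that
\begin{enumerate}
\item each $X_i$ is absolutely indecomposable modulo $\varpi^2$;
\item $\pair{X_i}{X_j}\leq\pair{X_i}{X_i}-2$ whenever $i\neq j$ and $n_i=n_j$.
\end{enumerate}
Then for infinitely many $n$ prime to $p(q-1)$ there is a $\chi\in\Irr(\GL_n(R))$ with the following property. If $\GL_n(R')$ has an irreducible character of degree $\chi(1)$, then there are absolutely indecomposable $X'_i\in\M_{n_i}(R')$ with
\[
\pair{X'_i}{X'_j}=\pair{X_i}{X_j}\qquad\text{for all }i,j.
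\]
\end{prop}

\begin{proof}
The integer vectors with $0<b_1<\dots<b_k<2b_1$ and $(b_1,\dots,b_k)\equiv(1,0,\dots,0)$ modulo $p(q-1)$ are Zariski dense. Choose one which is not a zero of any non-zero integer polynomial of degree at most $2$ with coefficients bounded by $2kp^2$ in absolute value. Put $C=\sum_in_ib_i$. Choose $u$ and $M>uC$ as in Lemma~\ref{lem:hooks}, both prime to $p(q-1)$, and put $m_i=Mb_i$ and $n=CuM$.

We first construct $\chi$. Let $X\in E=\M_n(R)$ be block diagonal with $um_i$ blocks equal to $X_i$ for each $i$, and let the $e_a$ be the projections onto the blocks. Start a chain for $\tau_X$ with
\begin{align*}
I_1&=\varpi^{r-1}E,&A_1&=\{y\mid[X,y]\in\varpi E\},\\
I_2&=\varpi^{r-2}A_1,&A_2&=\{y\mid[X,y]\in\varpi^2E\}+\varpi E.
\end{align*}
The formula for $A_2$ holds because, modulo $\varpi$, the orthogonal complement of the centraliser of $X$ under the trace form is $[X,E]$. Also $I_2\subseteq\varpi E\subseteq A_2$, as $r\geq3$. Prolong this to a terminal chain. By (1), the algebra $e_aA_2e_a$ is local with residue field $\F_q$, and hence so is $e_aAe_a$. Thus Lemma~\ref{lem:lengths} applies.

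Projections onto copies of the same $X_i$ are conjugate in the centraliser of $X$, so they belong to the same factor of $S$. If $e_a$ and $e_b$ belong to the same factor, then they have equal rank and $\gamma_{ab}=\gamma_{aa}$. By (2), they then project onto copies of the same $X_i$. Hence $S=\prod_i\M_{um_i}(\F_q)$. Indexing by the factors, we have $\gamma_{ii}=\pair{X_i}{X_i}-1$, and $\gamma_{ij}=\pair{X_i}{X_j}$ for $i\neq j$. By Lemma~\ref{lem:linearise}, the chain is terminal for a multiplicative function too. Let $\chi$ be given by Lemma~\ref{lem:degree}, for the pairs $(1,(m_i^u))$.

Now let $\chi'\in\Irr(\GL_n(R'))$ have degree $\chi(1)$. The two groups have the same order, so $\cod\chi'=\cod\chi$. Write $\cod\chi'$ in the form \eqref{eq:degree}, with algebras $A'$ and $S'$ and a family $(f_c,\mu_c)$.

The numbers $q^h-1$, $h\geq1$, are multiplicatively independent. Indeed, by Zsigmondy's theorem a relation can only involve $h\leq2$. A relation between $q-1$ and $q+1$ would make both of them powers of $2$, whereas $q\geq5$. Comparing the parts of $\cod\chi'$ and $\cod\chi$ prime to $p$ therefore gives $\bigsqcup_cf_cH(\mu_c)=\bigsqcup_iH(m_i^u)$. By \eqref{eq:size} and Lemma~\ref{lem:hooks}, the family consists of $k$ pairs $(1,\mu_i)$, where $\mu_i$ is $(m_i^u)$ or its transpose. In particular, $S'$ is split. Moreover $\sum_i\nu_ib_i=\sum_in_ib_i$ and $\nu_i\leq C/b_1<2kp$, so $\nu_i=n_i$ by the choice of the $b_i$.

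Decompose $1$ into primitive orthogonal idempotents of $A'$. Allot $um_i$ of them to each index $i$, taken from the factor to which $i$ is attached; these have rank $n_i$. Lemmas~\ref{lem:linearise} and~\ref{lem:lengths} now apply to the chain of $\chi'$. Choosing one idempotent allotted to each $i$, we obtain absolutely indecomposable matrices $X'_i\in\M_{n_i}(R')$ and numbers $\gamma'_{ij}$.

Let $\Theta$ be the set of $i$ for which $\mu_i\neq(m_i^u)$. Comparing the powers of $q$ in $\cod\chi'$ and $\cod\chi$ gives
\[
u^2\sum_{i,j}m_im_j(\gamma'_{ij}-\gamma_{ij})=2\sum_i\big(\kappa(\mu_i)-\kappa(m_i^u)\big)=\sum_{i\in\Theta}um_i(m_i-u).
\]
Dividing by $uM^2$, we see that $(u/M)\sum_{i\in\Theta}b_i$ is an integer. As $M>uC$, the set $\Theta$ is empty, and $\sum_{i,j}b_ib_j(\gamma'_{ij}-\gamma_{ij})=0$. The $\gamma_{ij}$ and $\gamma'_{ij}$ are symmetric and lie between $0$ and $p^2$, so $\gamma'_{ij}=\gamma_{ij}$ by the choice of the $b_i$.

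If two indices $i\neq j$ were attached to the same factor of $S'$, then $n_i=n_j$ and $\gamma_{ij}=\gamma'_{ij}=\gamma'_{ii}=\gamma_{ii}$, contrary to (2). Lemma~\ref{lem:lengths} thus gives $\pair{X'_i}{X'_j}=\pair{X_i}{X_j}$ for all $i,j$.
\end{proof}

\section{The second main result}\label{sec:B}

\subsection{A family of polynomials}

Let $T$ be a quotient of length $l$ of a discrete valuation ring with residue field $\F_q$. Inside $\pair{\cdot}{\cdot}$, a monic polynomial over $T$ will stand for its companion matrix. Thus
\[
\pair fY=\len\ker f(Y),\qquad\pair fg=\len T[y]/(f,g).
\]
In particular, $\pair fg=l\deg f$ if and only if $f$ divides $g$.

\begin{lem}\label{lem:companion}
If $Y\in\M_m(T)$ and $\pair YY=lm$, then $Y$ is conjugate to a companion matrix.
\end{lem}

\begin{proof}
Lift $Y$ to the valuation ring. At least $m$ elementary divisors of $Z\mapsto[Y,Z]$ are zero, so the hypothesis says that exactly $m$ are zero and the others are units. The reduction of $Y$ to $\F_q$ therefore has an $m$-dimensional centraliser, and hence a cyclic vector. Now apply Nakayama's lemma.
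\end{proof}

Let $l\geq3$, $D=2^{l-1}$ and $p>2^l$, and take $T=\F_q[z]/z^l$. For $U\subseteq\F_p$ put
\[
f_U=\prod_{a\in U}(y-az)\in T[y],\qquad\text{and let}\qquad\cP=\{f_U\mid1\leq|U|\leq D\}.
\]
Different sets $U$ can give the same polynomial, and it is these coincidences which detect the characteristic.

If $f\neq g$ in $\cP$ both have degree $m$, then $f-g$ is a non-zero element of total degree $m$ in the graded ring $T[y]/(f)$. The socle of this ring is spanned by $z^{l-1}y^{m-1}$, which has larger degree. So $f-g$ generates an ideal of length at least $2$, that is,
\begin{equation}\label{eq:gap}
\pair fg\leq\pair ff-2.
\end{equation}

\begin{lem}\label{lem:Prouhet}
Let $T'$ be a quotient of length $l$ of a discrete valuation ring with residue field $\F_q$, and let $\mfn$ be its maximal ideal. Suppose that there are matrices $Y_f\in\M_{\deg f}(T')$, for $f\in\cP$, with $\pair{Y_f}{Y_g}=\pair fg$ for all $f,g$. Then $p\in\mfn^{l-2}$.
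\end{lem}

\begin{proof}
By Lemma~\ref{lem:companion}, $Y_{f_U}$ is conjugate to the companion matrix of a monic $F_U\in T'[y]$, which depends only on $f_U$. Put $F_\emptyset=1$. For $|U|<D$ and $a\notin U$, the polynomial $F_U$ divides $F_{U\cup\{a\}}$; write the quotient as $y-\phi_U(a)$. For distinct $a,b\notin U$ we have
\[
l|U|+\len T'/(\phi_U(a)-\phi_U(b))=\pair{F_{U\cup\{a\}}}{F_{U\cup\{b\}}}=\pair{f_{U\cup\{a\}}}{f_{U\cup\{b\}}}=l|U|+1.
\]
So $\phi_U(a)-\phi_U(b)$ generates $\mfn$. If $|U|\leq D-2$, then also
\[
(y-\phi_U(a))(y-\phi_{U\cup\{a\}}(b))=(y-\phi_U(b))(y-\phi_{U\cup\{b\}}(a)).
\]
Evaluating at $y=\phi_U(a)$ gives $\phi_{U\cup\{b\}}(a)\equiv\phi_U(a)$ modulo $\mfn^{l-1}$. Hence $\phi_U(a)$ modulo $\mfn^{l-1}$ is independent of $U$, and it defines a function $\phi:\F_p\to T'/\mfn^{l-1}$. The coefficient of $y^{|U|-1}$ in $F_U$ is congruent to $-\sum_{a\in U}\phi(a)$.

We now use Prouhet's construction (see \cite{Wright}). Let $\theta$ be the shift operator, $(\theta\phi)(a)=\phi(a+1)$, and put
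\[
\Pi=\prod_{i=0}^{l-1}(1-\theta^{2^i})=\sum_{j=0}^{2^l-1}\varepsilon_j\theta^j,\qquad\varepsilon_j=\pm1.
\]
Over $\Z$, the operator $\Pi$ kills all polynomials of degree less than $l$. So for $a\in\Z$ the two sets $U_\pm=\{a+j\mid\varepsilon_j=\pm1\}$ have $D$ elements each and the same power sums in degrees less than $l$. They therefore have the same elementary symmetric functions in those degrees. Since $p>2^l$, we may view them as subsets of $\F_p$, and since $z^l=0$ we get $f_{U_+}=f_{U_-}$. Hence $F_{U_+}=F_{U_-}$, and so $\Pi\phi=0$.

The local ring $\Z_{(p)}[\theta]/(\theta^p-1)$ acts on the functions $\F_p\to T'/\mfn^{l-1}$. As $p$ is odd, each $1-\theta^{2^i}$ is a unit multiple of $\theta-1$ in this ring. Thus $(\theta-1)^l\phi=0$, and so $(\theta-1)^p\phi=0$. Expanding $(1+(\theta-1))^p=1$ shows that $(\theta-1)^p$ is a unit multiple of $p(\theta-1)$. Hence $p(\phi(1)-\phi(0))=0$ in $T'/\mfn^{l-1}$. Since $\phi(1)-\phi(0)$ generates the maximal ideal, $p\in\mfn^{l-2}$.
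\end{proof}

\subsection{Passing to a ramified extension}

With $l=r$, Lemma~\ref{lem:Prouhet} would only lead to $p\in\mfp^{r-2}$. We gain the last power of $\mfp$ by applying it to a ramified cubic extension.

Let $r\geq2$. Call $X\in\M_{3m}(R)$ \emph{cubic} if $X^3=\varpi\Xi$ for some $\Xi$ and the kernel of $X$ modulo $\varpi$ has dimension at most $m$. Equivalently, $X$ modulo $\varpi$ has $m$ nilpotent Jordan blocks of size $3$. Let $V_X=R^{3m}$ be the corresponding $R[x]$-module. Modulo $\varpi^{r-1}$, the matrix $\Xi$ is unique and commutes with $X$. So $\bar V_X=V_X/\varpi^{r-1}V_X$ is a module over
\[
B=\cO_{r-1}[x,\xi]/(x^3-\varpi\xi),
\]
with $\xi$ acting as $\Xi$.

\begin{lem}\label{lem:cubic}
Let $X$ and $X'$ be cubic, of sizes $3m$ and $3m'$. Then reduction gives a surjection
\[
\Hom_{R[x]}(V_X,V_{X'})\longrightarrow\Hom_B(\bar V_X,\bar V_{X'}),
\]
with kernel of length $3mm'$. If $\len(V_X/xV_X)=m$, then $\xi$ acts invertibly on $\bar V_X$.
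\end{lem}

\begin{proof}
Choose $v_1,\dots,v_m$ such that the $x^iv_j$ with $0\leq i\leq2$ form an $R$-basis of $V_X$. Then $V_X$ is presented by the generators $v_j$ and relations $x^3v_j=\varpi\sum_iP_{ij}(x)v_i$, with $\deg P_{ij}\leq2$. The $B$-module with generators $v_j$ and relations $\xi v_j=\sum_iP_{ij}(x)v_i$ maps onto $\bar V_X$. It is spanned over $\cO_{r-1}$ by the $x^iv_j$ with $i\leq2$, so it equals $\bar V_X$.

The two $\Hom$ modules are thus identified with sets of $m$-tuples in $V_{X'}$ and $\bar V_{X'}$. By the form of the relations, the first is the full preimage of the second under $V_{X'}^m\to\bar V_{X'}^m$. This proves the first assertion.

The module $V_X/xV_X$ is the cokernel of $\varpi P(0)$ on $R^m$. If it has length $m$, then $P(0)$ is invertible. Since $\xi$ acts as $P(0)$ on $\bar V_X/(x,\varpi)\bar V_X$, the second assertion follows from Nakayama's lemma.
\end{proof}

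\subsection{The counterexample}

For $r\geq3$ put
\[
p_0(r)=r\big((r-1)(3\cdot2^{3r-4}+1)+3\big),\qquad\text{so that}\quad p_0(3)=591.
\]

\begin{thm}\label{thm:B}
Let $r\geq3$ and $p>p_0(r)$, and assume that $p\notin\mfp^{r-1}$. Then for infinitely many $n$ prime to $p$ there is a $d$ such that, for both $\G=\SL_n$ and $\G=\GL_n$,
\[
\Irr_d(\G(\F_q[t]/t^r))\neq\emptyset\qquad\text{and}\qquad\Irr_d(\G(\cO_r))=\emptyset.
\]
\end{thm}

\begin{proof}
Let $l=3(r-1)$, let $D$, $T$ and $\cP$ be as above, and put $L=3D+1$. Consider the following matrices over $\F_q[t]/t^r$:
\begin{itemize}
\item the zero matrix $0$ of size one;
\item the companion matrices of $g_i=(x^L-t)^i$, for $1\leq i\leq r-1$, and of $g_r=x^3g_{r-1}$;
\item for each $f\in\cP$, the matrix $X_f$ of multiplication by $z(1+y)$ on the module $(\F_q[z]/z^{3r})[y]/(\tilde f)$, where $\tilde f$ is a monic lift of $f$ and $t$ acts as $z^3$.
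\end{itemize}
All of them are nilpotent modulo $t$, and their sizes are at most $(r-1)L+3<p/r$.

The matrix $X_f$ is cubic of size $3\deg f$, and $\pair{X_f}0=\deg f$. We have $\bar V_{X_f}=T[y]/(f)$, with $\xi=(1+y)^3$. Since $y$ is nilpotent and $p\neq3$, the binomial series expresses $y$, and then $z$, in terms of $x$ and $\xi$. So a map between these modules is $B$-linear if and only if it is $T[y]$-linear, and Lemma~\ref{lem:cubic} gives
\begin{equation}\label{eq:Gram}
\pair{X_f}{X_g}=3\deg f\deg g+\pair fg.
\end{equation}

We check the hypotheses of Proposition~\ref{prop:transfer}. By Lemma~\ref{lem:cubic} with $r=2$, the centraliser of $X_f$ modulo $t^2$ maps onto the local ring $(\F_q[z]/z^3)[y]/(f)$ with nilpotent kernel. This gives (1) for the $X_f$, and (1) is clear for the other matrices. Two matrices on the list have equal size only if they are $X_f$ and $X_g$ with $\deg f=\deg g$. So (2) follows from \eqref{eq:gap} and \eqref{eq:Gram}.

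Apply the proposition with $\F_q[t]/t^r$ as the first ring and $\cO_r$ as the second. Let $n$ and $\chi$ be as provided there, and put $d=\chi(1)$. As $n$ is prime to $p(q-1)$, over either ring $\GL_n$ is the direct product of $\SL_n$ and the scalars. It is therefore enough to show that $\Irr_d(\GL_n(\cO_r))$ is empty.

Suppose that it is not. Then we obtain absolutely indecomposable matrices over $\cO_r$ with the same sizes and the same numbers $\pair\cdot\cdot$ as those on the list. Subtracting one scalar from all of them, we may assume that the matrix of size one is $0$. Each of them has a single eigenvalue modulo $\varpi$ and pairs non-trivially with $0$, so it is nilpotent modulo $\varpi$. Write $X'_f$ for the matrix corresponding to $X_f$.

We claim that $X'_f$ is cubic. By Lemma~\ref{lem:companion}, the matrix corresponding to $g_i$ is conjugate to the companion matrix of a monic $G_i\in\cO_r[x]$, and $G_{i-1}$ divides $G_i$, where $G_0=1$. Put $Q_i=G_i/G_{i-1}$. Modulo $\varpi$ we have $Q_i\equiv x^L$ for $i<r$, and $Q_r\equiv x^3$. Since $\pair{G_{r-1}}0=\pair{g_{r-1}}0=r-1$, each of $Q_1(0),\dots,Q_{r-1}(0)$ has valuation exactly one.

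The size of $X'_f$ is less than $L$, so $(X'_f)^{L-1}\in\varpi\cO_r[X'_f]$ by the Cayley--Hamilton theorem. Hence, for $i<r$, the matrix $Q_i(X'_f)$ is $\varpi$ times a unit of $\cO_r[X'_f]$. Now $g_r(X_f)=0$, so $\pair{G_r}{X'_f}=\pair{g_r}{X_f}=3r\deg f$, which means that $G_r(X'_f)=0$. Thus $\varpi^{r-1}Q_r(X'_f)=0$, that is, $(X'_f)^3\equiv0$ modulo $\varpi$. Finally,
\begin{equation}\label{eq:cokernel}
\len(V_{X'_f}/xV_{X'_f})=\pair{X'_f}0=\deg f,
\end{equation}
so the kernel of $X'_f$ modulo $\varpi$ has dimension at most $\deg f$. This proves the claim.

Put $\bar V_f=\bar V_{X'_f}$. By Lemma~\ref{lem:cubic} and \eqref{eq:Gram},
\begin{equation}\label{eq:Hom}
\len\Hom_B(\bar V_f,\bar V_g)=\pair fg>0.
\end{equation}
By the same lemma and \eqref{eq:cokernel}, $\xi$ acts invertibly on $\bar V_f$. The ring $\Hom_B(\bar V_f,\bar V_f)$ is a quotient of the centraliser of $X'_f$, so it is local with residue field $\F_q$. Hence $\xi$ has a single eigenvalue on $\bar V_f/\varpi\bar V_f$, and it lies in $\F_q^\times$. By \eqref{eq:Hom} this eigenvalue does not depend on $f$. Let $\omega\in\cO^\times$ be a lift of it.

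Using the binomial series, define operators on all the $\bar V_f$ by
\[
1+y=(\xi/\omega)^{1/3},\qquad z=x(1+y)^{-1}.
\]
Then $z^3=\omega\varpi$. So $\bar V_f$ is a $T'[y]$-module, where $T'=\cO_{r-1}[z]/(z^3-\omega\varpi)$ is the quotient of length $l$ of the discrete valuation ring $\cO[z]/(z^3-\omega\varpi)$. By \eqref{eq:cokernel}, $\bar V_f$ is generated over $T'$ by $\deg f$ elements. It has length $l\deg f$, so it is free of rank $\deg f$. Let $Y_f$ be the matrix of $y$ in some $T'$-basis.

A map $\bar V_f\to\bar V_g$ is $B$-linear if and only if it is $T'[y]$-linear, so \eqref{eq:Hom} says that $\pair{Y_f}{Y_g}=\pair fg$. By Lemma~\ref{lem:Prouhet}, $p\in z^{l-2}T'$. But the non-zero elements of $\cO_{r-1}$ have valuation at most $l-3$ in $T'$. Hence $p=0$ in $\cO_{r-1}$, contrary to our assumption.
\end{proof}

If $p\in\mfp^{r-1}$, then $\cO_{r-1}\cong\F_q[t]/t^{r-1}$. Theorems~\ref{thm:A} and~\ref{thm:B} therefore combine to give the following.

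\begin{cor}
Let $r\geq3$ and $p>p_0(r)$. Then $\C[\SL_n(\cO_r)]\cong\C[\SL_n(\F_q[t]/t^r)]$ for all $n$ if and only if $p\in\mfp^{r-1}$. The same is true with $\GL_n$ in place of $\SL_n$.
\end{cor}

\begin{rem}
The values of $n$ in Theorem~\ref{thm:B} are very large, and we have not tried to find the least one. For $\cO_r=W_r(\F_q)$ with $r$ fixed, it must tend to infinity with $p$, by \cite{Hadas}. The bound $p_0(r)$ comes from the logarithms in Lemma~\ref{lem:linearise}, and our argument does not decide whether the corollary holds for smaller primes.
\end{rem}

\end{document}
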